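# Settling the Communication Complexity of Submodular Public Projects, with a Stronger Lower Bound for Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players hold monotone submodular valuations over $m$ items and want $k$ items that maximize the sum of their values. The greedy algorithm achieves a $(1-1/e)$-approximation with polynomial communication. We prove that a $(1-1/e+\varepsilon)$-approximation requires $2^{\Omega(m)}$ communication for every constant $\varepsilon>0$. This determines the optimal ratio for submodular public projects with any number $n\ge2$ of players. The previous lower bound, due to Dobzinski and Vondrák [SODA 2013], excluded only ratios above $3/4$.

The proof constructs submodular functions with exponentially many prescribed peaks and valleys. The same construction shows that a $0.77$-approximation for submodular combinatorial auctions requires $2^{\Omega(m)}$ communication, improving on $1-1/(2e)\approx0.816$. It also lowers the integrality gap bound for the configuration LP from $0.782$ to $0.77$.

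## 1 Introduction

In a *combinatorial public project* [PSS08], there are $n$ players and a set $M$ of $m$ items, and player $i$ has a valuation $v_i:2^M\to\mathbb R_+$. The goal is one set $S$ of at most $k$ items that maximizes $\sum_i v_i(S)$. With submodular valuations, this is the distributed form of cardinality-constrained submodular maximization: the objective is a sum, and each summand is known to one party. In a *combinatorial auction*, the players instead receive disjoint sets $S_i$, and the objective is $\sum_i v_i(S_i)$.

The greedy algorithm approximates public projects within $1-1/e$ using polynomial communication [NWF78]. We ask whether players with unlimited computational power, who may exchange any polynomial number of bits, can do better.

**Oracle and Computational Bounds.** The ratio $1-1/e$ is optimal for polynomially many value queries [NW78], and it is NP-hard to beat for explicit coverage functions [Fei98]. Neither fact answers the question. A player can find her own optimum without communicating, and she can transmit an explicit coverage function in full.

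**Communication Bounds: The Submodular Gap.** For auctions, the optimal ratio with polynomial communication is $1-1/e$ for XOS valuations and $1/2$ for subadditive valuations [DS06, Fei09, DNS10]. The XOS lower bound takes a maximum over exponentially many *clauses*, and a maximum does not preserve submodularity.

Dobzinski and Vondrák [DV13] introduced *multi-peak* submodular functions as a substitute. They excluded ratios above $3/4$ for public projects and above $1-1/(2e)$ for auctions. To our knowledge, neither bound has been improved since. We close the first gap and narrow the second.

> **Main Result (Informal).** Beating $1-1/e$ by a constant for submodular public projects requires exponential communication, already for two players. For submodular auctions, so does a $0.77$-approximation.

The public project bound is tight. We do not determine the optimal ratio for auctions, which now lies between the $1-1/e+10^{-5}$ of Feige and Vondrák [FV10] and $0.77$.

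**Brief Overview of Approach: Controlling the Cross-Terms.** Our auction bound draws loosely on an idea from the separation of truthful and non-truthful auctions by Assadi, Khandeparkar, Saxena and Weinberg [AKSW20], which builds on [BMW18]. They hide a *special* clause among exponentially many *regular* ones. They then use correlated *bases* to control the *cross-terms*, so that regular clauses obstruct the other player more than independent random sets would, while the special clauses still fit together.

Our constructions have a similar effect for submodular valuations and interactive protocols. For public projects, each regular clause of one player is nearly worthless to the other. For auctions, a system of bases makes the use of regular clauses costly to everybody else. Both arguments need a submodular function that can respond to many overlapping clauses at once, and constructing it is our main technical step.

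### 1.1 Related Work

**Communication lower bounds.** Embedding set disjointness in a large family of sets goes back to Nisan [Nis02]. The closest work to ours is [DV13], from which we take the notion of a peak. The interval $[1-1/e+10^{-5},\,1-1/(2e)]$ for auctions is recorded as the state of the art in [RTWZ24]. That paper, [AKSW20] and [Qiu26] prove lower bounds that rely on incentive constraints. Our bounds hold for all protocols.

**Constructions of submodular functions.** Balcan and Harvey [BH11] construct matroids whose rank is low on a superpolynomial family of prescribed sets. Our valleys are smooth analogues of these sets, and they can coexist with peaks.

Functions of the form $1-\prod_j(1-x_j)$, flattened near a symmetric point, come from the value-oracle bounds of [MSV08, Von13]. Feige and Vondrák [FV10] give an integrality gap of $0.782$ for the configuration LP. Without bases, our auction calculation leads to this same constant, and we claim no novelty for that part of the calculation. The product gadget that defines our bases has the familiar form of a dictatorship test.

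### 1.2 Roadmap

Section 2 states the results and Section 3 sketches the proofs. Section 4 collects preliminaries. Section 5 constructs the valuations, and Sections 6 and 7 prove the two lower bounds. Appendix A verifies the numerical inequalities.

## 2 Problem Statement and Main Result

A *valuation* is a monotone submodular function $v:2^M\to\mathbb R_+$ with $v(\emptyset)=0$. Each player knows only her own valuation.

**Execution of a Protocol.** The players share random coins and write messages on a common blackboard for any number of rounds. The transcript and the coins determine a feasible output.

**Properties of a Protocol.** The *communication* of a protocol is the worst-case number of bits written. A protocol is *$\alpha$-approximate* if, on every input, the expected value of its output is at least $\alpha$ times the optimum.

### 2.1 Formal Statement of Our Main Result

**Theorem 2.1 (Main Result).** *For every $\varepsilon>0$ there is $c>0$ such that, for all sufficiently large $m$ and a suitable $k$, every $(1-1/e+\varepsilon)$-approximate protocol for the two-player submodular public project problem has communication at least $2^{cm}$.*

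Adding players with zero valuations extends the theorem to every $n\ge2$. Greedy matches it using $O(km)$ reported values per player.

**Theorem 2.2.** *There are constants $n$ and $c>0$ such that, for all sufficiently large $m$, every $0.77$-approximate protocol for $n$-player submodular auctions has communication at least $2^{cm}$. The same holds when the objective is the minimum or the geometric mean of the players' values.*

The *configuration LP* assigns weights $p_{i,S}\ge0$, with total weight at most one for each player and at most one on the sets containing each item. It maximizes $\sum_{i,S}p_{i,S}\,v_i(S)$.

**Corollary 2.3.** *There is a submodular auction whose optimum is less than $0.77$ times the value of its configuration LP.*

## 3 Detailed Proof Sketch

This section is informal, and the proofs do not depend on it.

### 3.1 From Disjoint Peaks to Overlapping Peaks

Let the clauses $A_1,\dots,A_N$ be sets of size $k$, and write $y=|S|/k$ and $x_j=|S\cap A_j|/k$. If the clauses were disjoint, we could use $1-e^{-H}$, where
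$$H=y+\sum_j\int_0^{x_j}(\rho(s)-1)\,ds .$$
Submodularity amounts to $\rho'\le\rho^2$. The extremal choice $\rho(s)=1/(1-s)$ gives each clause value $1$, whereas a generic set of size $k$ has value $1-1/e$. We call such a clause a *peak*. Letting $\rho$ fall quickly from $1$ to almost $0$ instead gives a *valley*.

Exponentially many clauses must overlap. If two items lie together in several peaks, their mixed derivative collects one positive term from each peak, and submodularity fails. The construction in [DV13] lets a set respond to only one peak, and it loses a constant factor in the process.

We let a set respond to many peaks. We keep $\rho=1$ until $x_j$ passes a small threshold, so only boundedly many clauses matter at any point. The items lying in two of these clauses have tiny total mass $\Omega$, and we subtract $C\Omega^2/2$ from $H$ for a large constant $C$. This barely changes values or marginal values. However, it subtracts at least $C$ from the mixed derivative of every offending pair.

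### 3.2 Cross-Terms for Public Projects

With peaks alone, Alice can choose one of her clauses and obtain value $1$, while Bob still obtains $1-1/e$. We therefore make every clause that is not a peak for a player into a valley for that player. Unless the players have a common peak, whatever one gains from her peaks is offset by the other's loss.

### 3.3 Cross-Terms for Auctions

In an auction, a player rarely receives much of another player's clause, so valleys do not help directly. With independent random clauses, the players can claim several peaks each and reach about $0.782$.

We add to each valuation a term that asks for a $1/n$ share of each of many *bases*. Each of a player's own clauses supplies exactly this share. Another player's clause contains either none of a basis or almost all of it. The special clauses form a partition and satisfy every basis, whereas using regular clauses leaves a constant fraction of the bases short.

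### 3.4 Summary of Outline

The proofs establish three properties:

- Peaks and valleys can be prescribed on any family with small intersections, at arbitrarily small loss.
- In a public project, valleys cancel the gain from peaks that are not common to both players.
- In an auction, an item claimed by just one relevant clause and awarded to that clause's owner causes a loss on the bases.

## 4 Technical Preliminaries

In *$n$-player unique disjointness*, player $i$ holds $X_i\subseteq[N]$. The sets are promised either to be pairwise disjoint (the *disjoint case*), or to have one common element and be otherwise disjoint (the *intersecting case*).

**Theorem 4.1 ([BJKS04]).** *Every randomized blackboard protocol that decides this problem with error at most $1/3$ has communication $\Omega(N/n^2)$.*

**Lemma 4.2.** *Let $n$ and $0<a<b$ be constants. Suppose each player can turn $X_i$ into a valuation with values in $[0,1]$, so that the optimum is at most $a$ in the disjoint case and at least $b$ in the intersecting case. Then, for every constant $\alpha>a/b$, an $\alpha$-approximate protocol has communication $\Omega(N)$.*

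*Proof.* The output has value at most $n$. In the intersecting case, its value therefore exceeds $(a+\alpha b)/2$ with probability at least $(\alpha b-a)/(2n)$. In the disjoint case, its value never exceeds $a$. Run the protocol a constant number of times, and let the players report their values to constant precision. This decides unique disjointness. ∎

Our valuations are real-valued, but this is inessential. One can add $\xi(2m|S|-|S|^2)/m^2$ and round down to a multiple of $\xi/(2m^2)$, for a small constant $\xi>0$. This preserves monotonicity and submodularity, and changes each value by at most $\xi$.

### 4.1 Designs and Notation

An *$\eta$-design* is a family $A_1,\dots,A_N$ of $k$-subsets of $M$ whose pairwise intersections have size at most $\eta k$. For $w\in[0,1]^M$, put
$$y=\frac1k\sum_{a\in M}w_a,\qquad x_j=\frac1k\sum_{a\in A_j}w_a,\qquad \hat x_j=(x_j-\delta)_+ ,$$
where $\delta$ is a parameter fixed by the context. We identify a set with its indicator vector. An item lying in $d$ clauses satisfies $d\le1+\binom d2$. Hence, for every $J\subseteq[N]$,
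$$\sum_{j\in J}x_j\le y+\binom{|J|}{2}\eta. \tag{1}$$

## 5 Our Construction

**Lemma 5.1 (Peaks and Valleys).** *For every $\delta\in(0,1/10)$ there are $\eta>0$ and an integer $K$ with the following property. For every $\eta$-design $A_1,\dots,A_N$ and every $P\subseteq[N]$, there is a valuation $f:2^M\to[0,1]$ such that:*

1. *$f(A_j)=1-3\delta$ for every $j\in P$.*
2. *If $|S|\le k/\delta$, then fewer than $K$ indices have $\hat x_j>0$, and $\sum_j\hat x_j\le y$.*
3. *If $|S|\le k/\delta$, then*
$$f(S)\le\delta+1-\exp\Big(-y+\sum_{j\in P}\hat x_j+(1-\delta)\sum_{j\notin P}\hat x_j\Big)\prod_{j\in P}(1-\hat x_j).$$

The rest of this section proves the lemma. Set
$$L=\Big\lceil1+\frac{1+\ln(1/\delta)}{\delta}\Big\rceil,\qquad K=\lceil8L/\delta\rceil .$$
We take $\eta\le1/K^2$ sufficiently small in terms of $\delta$. Constants in $O(\cdot)$ depend only on $\delta$.

### 5.1 Peaks and Valleys

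Fix three smooth functions on $[0,1]$:

- $\gamma$ vanishes on $[0,\delta]$, satisfies $0\le\gamma'\le1-\delta$, and has $\gamma'=1-\delta$ on $[2\delta,1]$.
- $\rho^-$ is nonincreasing, equals $1$ on $[0,\delta/2]$, and equals $\delta$ on $[\delta,1]$.
- $\chi$ takes values in $[0,1]$, vanishes on $[0,\delta/4]$, and equals $1$ on $[\delta/2,1]$.

Put $\rho^+=1/(1-\gamma)$. Let $\rho_j=\rho^+$ for $j\in P$ and $\rho_j=\rho^-$ otherwise. In both cases,
$$\delta\le\rho_j\le1/\delta,\qquad \rho_j'\le(1-\delta)\rho_j^2,\qquad \rho_j=1\text{ on }[0,\delta/2]. \tag{2}$$

Let $\Phi_j(x)=\int_0^x(\rho_j(s)-1)\,ds$. Since $0\le\gamma(x)\le(x-\delta)_+$, we have
$$\begin{aligned}0\le\Phi_j(x_j)&\le-\ln(1-\hat x_j)-\hat x_j&&(j\in P),\\ -(1-\delta)x_j\le\Phi_j(x_j)&\le-(1-\delta)\hat x_j&&(j\notin P).\end{aligned}\tag{3}$$

### 5.2 The Function $H$

From now on, $\rho_j$ and $\rho'_j$ are evaluated at $x_j$. For each item $a$, define
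$$r_a=\prod_{j:\,a\in A_j}\rho_j,\qquad e_a=r_a-1-\sum_{j:\,a\in A_j}(\rho_j-1),\qquad c_a=\sum_{j<j':\,a\in A_j\cap A_{j'}}\chi(x_j)\chi(x_{j'}).$$
Then set
$$E=\frac1k\sum_a w_ae_a,\qquad \Omega=\frac1k\sum_a w_ac_a,\qquad H=y+\sum_j\Phi_j(x_j)+E-\frac C2\,\Omega^2,$$
where $C=C(\delta)$ is chosen below. The term $E$ makes the effects of different clauses on an item multiply, which keeps its marginal value positive. The last term repairs the mixed derivatives.

Write $\partial_a=k\,\partial/\partial w_a$, so that $\partial_ay=1$ and $\partial_ax_j=\mathbf 1[a\in A_j]$.

**Lemma 5.2.** *At every $w\in[0,1]^M$ with $y\le L$, we have $E=O(\eta)$ and $\Omega=O(\eta)$. Moreover, for all distinct items $a,b$,*
$$\partial_aH>0,\qquad \partial_a\partial_bH\le\partial_aH\cdot\partial_bH .$$

*Proof.* Call $j$ *active* if $x_j\ge\delta/4$. There are fewer than $K$ active indices, since otherwise (1) applied to $K$ of them would give $2L\le L+1/2$. Each inactive index has $\rho_j=1$, $\Phi_j=0$ and $\chi(x_j)=0$ throughout a neighborhood of $w$, so it can be ignored. In particular,
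$$\delta^K\le r_a\le\delta^{-K},$$
and $e_a$, $c_a$ and their first two $\partial$-derivatives are $O(1)$.

If $a$ lies in at most one active clause, then $e_a$ and $c_a$ vanish in a neighborhood of $w$. At most $K^2\eta k$ items lie in two or more active clauses. Therefore
$$E=O(\eta),\qquad \partial_aE=e_a+O(\eta),\qquad \partial_a\partial_bE=\partial_be_a+\partial_ae_b+O(\eta),$$
$$\Omega=O(\eta),\qquad \partial_a\Omega=c_a+O(\eta),\qquad \partial_a\partial_b\Omega=O(1).$$
We also have $\partial_be_a=\sum_{j:\,a,b\in A_j}\rho_j'\,(r_a/\rho_j-1)$. Substituting these expressions gives
$$\partial_aH=r_a+O(\eta),\qquad \partial_a\partial_bH=\Sigma_{ab}-Cc_ac_b+O(\eta), \tag{4}$$
where
$$\Sigma_{ab}=\sum_{j:\,a,b\in A_j}\rho_j'\Big(\frac{r_a}{\rho_j}+\frac{r_b}{\rho_j}-1\Big).$$
The quantity $|\Sigma_{ab}|$ is bounded by a constant that depends only on $\delta$ and does not involve $C$. Choose $C$ to be this constant.

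Call $j$ *engaged* if $x_j>\delta/2$. Engaged indices have $\chi(x_j)=1$, and all other indices have $\rho_j=1$ and $\rho_j'=0$. We distinguish three cases.

- **Each of $a,b$ lies in at least two engaged clauses.** Then $c_ac_b\ge1$, so $\Sigma_{ab}-Cc_ac_b\le0$.
- **No engaged clause contains both items.** Then $\Sigma_{ab}=0$.
- **Otherwise.** One of the items, say $b$, lies in exactly one engaged clause $A_j$, and $a\in A_j$ as well. Then $r_b=\rho_j$, and (2) gives $\Sigma_{ab}=\rho_j'r_a/\rho_j\le(1-\delta)r_ar_b$.

In every case, $\partial_a\partial_bH\le(1-\delta)r_ar_b+O(\eta)$. By (4), $\partial_aH\,\partial_bH=r_ar_b+O(\eta)$. Since $r_a,r_b\ge\delta^K$, both claimed inequalities hold when $\eta$ is sufficiently small. ∎

### 5.3 The Valuation

*Proof of Lemma 5.1.* Let $F=1-e^{-H}$, and define
$$f(S)=\begin{cases}\min\{F(S),\,1-3\delta\}&\text{if }|S|\le Lk,\\ 1-3\delta&\text{otherwise.}\end{cases}$$

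**The function is a valuation.** We have $f(\emptyset)=0$. On the region $y\le L$, Lemma 5.2 gives $\partial_aF>0$ and
$$\partial_a\partial_bF=e^{-H}(\partial_a\partial_bH-\partial_aH\,\partial_bH)\le0 .$$
Integrating along edges and squares of the cube shows that $F$ is monotone and submodular on the subsets of any set of size at most $Lk$. Taking the minimum with a constant preserves both properties.

By (1), (3) and Lemma 5.2, $H\ge\delta y-O(\eta)$ on this region. Hence $H\ge\ln(1/\delta)$ when $L-1\le y\le L$, and so $f(S)=1-3\delta$ whenever $|S|\ge Lk-1$. This proves that $f$ is monotone everywhere.

It remains to check $f(S+a)+f(S+b)\ge f(S)+f(S+a+b)$ for distinct $a,b\notin S$. We have shown this when $|S|+2\le Lk$. In all other cases, the four values are equal.

**Item 1.** At $S=A_j$, only $j$ is active, because $\eta<\delta/4$. Thus $E=\Omega=0$, and for $j\in P$,
$$H=\int_0^1\rho^+\ \ge\ \int_0^1\frac{\gamma'}{1-\gamma}\ =\ -\ln(1-\gamma(1))\ \ge\ \ln\frac1{3\delta}.$$
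It follows that $f(A_j)=1-3\delta$.

**Item 2.** Since $y\le1/\delta\le L$, the set $J=\{j:x_j>\delta\}$ has fewer than $K$ elements. As $K\eta\le\delta$, inequality (1) gives $\sum_{j\in J}x_j\le y+|J|\delta$.

**Item 3.** By (3) and Lemma 5.2, $H\le H^*+O(\eta)$, where
$$H^*=y-\sum_{j\in P}\hat x_j-(1-\delta)\sum_{j\notin P}\hat x_j-\sum_{j\in P}\ln(1-\hat x_j).$$
Item 2 gives $H^*\ge0$. Hence $f(S)\le1-e^{-H^*}+O(\eta)$, and the error is at most $\delta$ for small $\eta$. ∎

**This is the first property of Section 3.4: the peaks and valleys can be assigned arbitrarily, and the loss vanishes with $\delta$.**

## 6 The Proof of Theorem 2.1

Fix a small $\delta$, and let $\eta$ be given by Lemma 5.1. Put $q=\lceil2/\eta\rceil$ and $k=\lfloor m/q\rfloor$. We use the items $[k]\times[q]$ and make the remaining items worthless.

Choose $N=\lfloor\exp(\eta^2k/4)\rfloor$ independent uniform functions $[k]\to[q]$, and let $A_1,\dots,A_N$ be their graphs. By Hoeffding's inequality, two graphs share more than $\eta k$ items with probability at most $\exp(-\eta^2k/2)$. A union bound shows that some choice is an $\eta$-design. Fix this choice publicly, and note that $N=2^{\Omega(m)}$.

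Given disjointness inputs $X_1,X_2\subseteq[N]$, player $i$ forms $v_i$ by applying Lemma 5.1 to the whole design with $P=X_i$.

**The intersecting case.** For $j\in X_1\cap X_2$, the set $A_j$ is feasible and has total value $2-6\delta$.

**The disjoint case.** Fix any $S$ with $|S|\le k$, and write
$$s_i=\sum_{j\in X_i}\hat x_j,\qquad u=\sum_{j\in[N]}\hat x_j .$$
Disjointness and Item 2 give $s_1+s_2\le u\le y\le1$. Item 3, together with $\prod_{j\in X_i}(1-\hat x_j)\ge1-s_i$, gives
$$1-v_i(S)\ge e^{u-1-\delta}(1-s_i)-\delta .$$
The function $(2-u)e^u$ is nondecreasing on $[0,1]$, so it is at least $2$ there. Adding the two inequalities, we obtain
$$2-v_1(S)-v_2(S)\ \ge\ e^{-1-\delta}(2-u)e^u-2\delta\ \ge\ \frac2e-3\delta .$$

The optimum in the disjoint case is therefore at most $2(1-1/e)+3\delta$. For sufficiently small $\delta$, its ratio to $2-6\delta$ is less than $1-1/e+\varepsilon$. Lemma 4.2 completes the proof. ∎

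## 7 The Proof of Theorem 2.2

Fix $\delta=10^{-4}$, with $\eta$ and $K$ from Lemma 5.1. Let $n\ge3/\eta$ be a sufficiently large constant, and let $R\ge K^2n^3$ be a fixed prime. Constants in $O(\cdot)$ still depend only on $\delta$.

### 7.1 Bases and Clauses

The items are $M=[T]\times[n]^R$, where $T=\lfloor m/n^R\rfloor$; leftover items are worthless. We call the first coordinate of an item its *slot*. Let $\mu$ be the uniform measure on $M$, and put $k=|M|/n$.

Fix functions $\sigma_1,\dots,\sigma_N:[T]\to[R]$ such that
$$\text{any two agree on at most }2T/R\text{ slots.} \tag{5}$$
Two random functions violate (5) with probability at most $\exp(-2T/R^2)$. We can therefore take $N=\lfloor\exp(T/R^2)\rfloor=2^{\Omega(m)}$.

**Definition 7.1 (Clauses).** For $j\in[N]$ and $i\in[n]$, let
$$A^i_j=\{(t,z)\in M:z_{\sigma_j(t)}=i\}.$$

For each $j$, the sets $A_j^1,\dots,A_j^n$ partition $M$ into sets of size $k$. For each $i$, the sets $A^i_j$ have pairwise intersections of size at most $(2/R+1/n)k\le\eta k$.

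**Definition 7.2 (Bases).** A *basis* of player $i$ is a pair $(t,b)$ with $t\in[T]$ and $b\in([n]\setminus\{i\})^R$. It defines a distribution $D_{i,t,b}$ on items $(t,z)$. Independently for each $r$, we set $z_r=i$ with probability $1/n$, and $z_r=b_r$ otherwise. Define
$$g_i(S)=\mathbb E_{(t,b)}\big[\min\{1,\ n\,D_{i,t,b}(S)\}\big],$$
where the basis is uniformly random.

The function $g_i$ is an average of truncated additive functions, so it is a valuation. It satisfies $g_i(A^i_j)=1$ for every $j$. Also, an item drawn from a uniformly random basis has distribution $\mu$.

Given her disjointness input $X_i$, player $i$ obtains $f_i$ from Lemma 5.1 applied to the design $(A^i_j)_{j\in X_i}$, with every clause a peak. Her valuation is
$$v_i=\tfrac45f_i+\tfrac15g_i .$$
In the intersecting case, the partition indexed by the common element gives every player value at least $1-3\delta=0.9997$.

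### 7.2 Key Technical Lemma: Regular Clauses Deplete the Bases

Suppose now that the $X_i$ are pairwise disjoint, and fix an allocation $(S_1,\dots,S_n)$. For $j\in X_i$, write
$$o(j)=i,\qquad A_j=A_j^i,\qquad x_j=|S_i\cap A_j|/k,\qquad \hat x_j=(x_j-\delta)_+ .$$

Let $I$ be the set of players with $|S_i|\le k/\delta$. All but at most $\delta n$ players belong to $I$. Let $J$ consist of the indices with $o(j)\in I$ and $\hat x_j>0$. By Item 2 of Lemma 5.1, each player owns fewer than $K$ indices of $J$. Finally, define the average loss on the bases,
$$W=1-\frac1n\sum_ig_i(S_i)\in[0,1].$$

**Lemma 7.3.** *For every $J'\subseteq J$, with $\tau=|J'|/n$,*
$$\frac1n\sum_{j\in J'}\hat x_j\le1-e^{-\tau}+O(n^{-1/2}), \tag{6}$$
$$\frac1n\sum_{j\in J'}\hat x_j\le1-(1+\tau)e^{-\tau}+W+O(n^{-1/2}). \tag{7}$$

*Proof.* Let $G=\bigcup_{j\in J'}(S_{o(j)}\cap A_j)$. Replacing $S_i$ by $G\cap S_i$ leaves $x_j$ unchanged for $j\in J'\cap X_i$. Applying Item 2 to $G\cap S_i$ and summing over $i\in I$ gives
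$$\frac1n\sum_{j\in J'}\hat x_j\le\mu(G).$$

Call a slot $t$ *clean* if the values $\sigma_j(t)$, $j\in J'$, are distinct. By (5), the fraction of slots that are not clean is at most $K^2n^2/R\le1/n$.

Let $Z$ count the clauses $A_j$, $j\in J'$, that contain a given item. Within a clean slot, $Z$ is binomial with parameters $|J'|$ and $1/n$. Since $\tau\le K$,
$$\mu(Z=0)=e^{-\tau}+O(1/n),\qquad \mu(Z=1)=\tau e^{-\tau}+O(1/n). \tag{8}$$
As $G\subseteq\{Z\ge1\}$, this proves (6). To prove (7), it suffices to show that
$$\mu(G\cap\{Z=1\})\le W+O(n^{-1/2}). \tag{9}$$

Call a basis $(t,b)$ of player $i$ *blocked* if $t$ is clean and $b_{\sigma_j(t)}=o(j)$ for some $j\in J'\setminus X_i$. Let $\Pr_i$ refer to drawing a uniform basis of player $i$ and then an item $(t,z)$ from it. We bound the minimum in $g_i$ by its first argument on unblocked bases and by its second on blocked bases. This gives
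$$1-W\le\frac1n\sum_i\Pr\nolimits_i(\text{not blocked})+\sum_i\Pr\nolimits_i\big(\text{blocked},\ (t,z)\in S_i\big). \tag{10}$$

**The first sum.** In a clean slot, the probability of not being blocked is
$$\Big(1-\frac1{n-1}\Big)^{|J'\setminus X_i|}\le e^{-\tau+K/n}.$$
The first term of (10) is therefore at most $e^{-\tau}+O(1/n)$.

**The second sum.** Put $U_i=\bigcup_{j\in J'\setminus X_i}A_j$. Let $Q_i(t,z)=|\{j\in J':z_{\sigma_j(t)}=i\}|$ in clean slots, and let $Q_i=0$ elsewhere.

Suppose $(t,z)\notin U_i$ and the basis is blocked by $j$. Then $z_{\sigma_j(t)}\ne b_{\sigma_j(t)}$, which forces $z_{\sigma_j(t)}=i$. Conditioned on $(t,z)$, each coordinate $b_r$ with $z_r=i$ is uniform on $[n]\setminus\{i\}$. By a union bound,
$$\Pr\nolimits_i\big(\text{blocked},\ (t,z)\in S_i\big)\le\mu(S_i\cap U_i)+\frac{\mathbb E_\mu[\mathbf 1_{S_i}Q_i]}{n-1}.$$

In a clean slot, $Q_i$ is binomial with mean at most $K$. Since the sets $S_i$ are disjoint,
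$$\sum_i\mathbb E_\mu[\mathbf 1_{S_i}Q_i]\le\mathbb E_\mu\big[\max_iQ_i\big]\le\Big(\sum_i\mathbb E_\mu[Q_i^2]\Big)^{1/2}\le\sqrt{n(K+K^2)} .$$

The sets $S_i\cap U_i$ are disjoint subsets of $\{Z\ge1\}$. They avoid $G\cap\{Z=1\}$, because an item in that set is allocated to the owner of the only clause of $J'$ containing it. Substituting into (10), we get
$$1-W\le e^{-\tau}+\mu(Z\ge1)-\mu(G\cap\{Z=1\})+O(n^{-1/2}).$$
Together with (8), this gives (9). ∎

**Inequality (6) holds for independent random clauses as well. Inequality (7) is the additional restriction supplied by the bases.**

### 7.3 Bounding the Welfare

Define $\Lambda(u)=\frac1n\sum_{j\in J}(\hat x_j-u)_+$, and apply Lemma 7.3 to $J'=\{j\in J:\hat x_j>u\}$. Up to additive errors of $O(n^{-1/2})$, we obtain
$$\Lambda(u)\le1-u+u\ln u\quad(0<u\le1),\qquad \Lambda(0.3)\le W,\qquad \Lambda(0.5)\le W/2. \tag{11}$$
The first bound follows from (6) by maximizing $1-e^{-\tau}-u\tau$ over $\tau$. The second follows from (7) and Fact A.1(a). The third follows from the average of (6) and (7), and Fact A.1(b).

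For $i\in I$, put $h_i=|S_i|/k-\sum_{j\in X_i}\hat x_j$, which is nonnegative by Item 2. Item 3 and Lemma A.2 give
$$f_i(S_i)\le\delta+1-e^{-h_i}\prod_{j\in X_i}(1-\hat x_j)\le\delta+0.3636+0.296\,\frac{|S_i|}k+\sum_{j\in X_i}\phi(\hat x_j),$$
where
$$\phi(x)=0.056(x-0.1)_++0.119(x-0.3)_++0.267(x-0.5)_++0.262(x-0.72)_+ .$$

The first bound in (11) is less than $0.67$ at $u=0.1$ and less than $0.0435$ at $u=0.72$. We also have $\sum_i|S_i|\le nk$, and the players outside $I$ contribute at most $\delta n$ in total. Therefore
$$\begin{aligned}\frac1n\sum_if_i(S_i)&\le2\delta+0.3636+0.296+0.056\cdot0.67+0.262\cdot0.0435\\&\qquad+(0.119+0.267/2)\,W+O(n^{-1/2})\\&\le0.7088+0.2525\,W+O(n^{-1/2}).\end{aligned}$$
For sufficiently large $n$, it follows that
$$\frac1n\sum_iv_i(S_i)\le\tfrac45(0.7088+0.2525\,W)+\tfrac15(1-W)+O(n^{-1/2})\le0.7692. \tag{12}$$

*Proof of Theorem 2.2.* In the intersecting case, all players can simultaneously obtain at least $0.9997$. In the disjoint case, (12) bounds their average value by $0.7692$, and hence also their minimum and their geometric mean. Since $0.7692/0.9997<0.77$, Lemma 4.2 applies to all three objectives. ∎

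*Proof of Corollary 2.3.* Take $T=R$, and identify $[T]$ and $[R]$ with $\mathbb F_R$. For $(i,c)\in[n]\times\mathbb F_R$, let $\sigma_{(i,c)}(t)=it+c$. Two distinct such functions agree on at most one slot, so (5) holds. The sets $X_i=\{i\}\times\mathbb F_R$ are pairwise disjoint, so (12) bounds the optimum by $0.7692\,n$.

Give weight $1/R$ to each of player $i$'s clauses $A^i_{(i,c)}$. The total weight on an item $(t,z)$ is $\sum_i|\{r:z_r=i\}|/R=1$. This is a feasible LP solution of value at least $0.9997\,n$. ∎

## A Omitted Proofs

**Fact A.1.** *For all $\tau\ge0$:*

*(a) $1-(1+\tau)e^{-\tau}\le0.3\,\tau$.*

*(b) $1-(1+\tau/2)e^{-\tau}\le\tau/2$.*

*Proof.* For (a), the right side minus the left side vanishes at zero and has derivative $0.3-\tau e^{-\tau}$. Its only interior local minimum is at the larger root $\tau_*$ of $\tau e^{-\tau}=0.3$, and it increases thereafter. Since $1.77e^{-1.77}>0.3$, we have $\tau_*>1.77$. The value at this minimum is $0.3(\tau_*+1/\tau_*)-0.7>0$.

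Part (b) is a rearrangement of $\tanh(\tau/2)\le\tau/2$. ∎

**Lemma A.2.** *For $h\ge0$ and $s_1,\dots,s_\ell\in[0,1]$, with $\phi$ as in Section 7.3,*
$$1-e^{-h}\prod_j(1-s_j)\le0.3636+0.296\Big(h+\sum_js_j\Big)+\sum_j\phi(s_j).$$

*Proof.* Let $\lambda=0.28$ and $\beta=1-\lambda-\lambda\ln(1/\lambda)<0.3636$. Define
$$\psi(s)=\begin{cases}-\lambda\ln(1-s)&\text{if }s\le0.72,\\ s-\beta&\text{if }s\ge0.72.\end{cases}$$
This function is convex, and $\psi(s)\ge\lambda s$. We first show that
$$1-e^{-h}\prod_j(1-s_j)\le\beta+\lambda h+\sum_j\psi(s_j). \tag{13}$$

If every $s_j$ is at most $0.72$, then (13) is the tangent inequality $1-e^{-z}\le\beta+\lambda z$ at $z=h-\sum_j\ln(1-s_j)$. Otherwise, say $s_1>0.72$. The left side is then
$$s_1+(1-s_1)\Big(1-e^{-h}\prod_{j\ge2}(1-s_j)\Big)\le s_1+\lambda\Big(h+\sum_{j\ge2}s_j\Big),$$
which gives (13) because $s_1=\beta+\psi(s_1)$.

It remains to show that $\psi(s)\le0.296s+\phi(s)$. The right side is piecewise linear, and both sides have slope $1$ beyond $0.72$. By convexity of $\psi$, it suffices to compare them at the following points.

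| $s$ | $0$ | $0.1$ | $0.3$ | $0.5$ | $0.72$ |
|---|---|---|---|---|---|
| upper bound on $\psi(s)$ | $0$ | $0.02951$ | $0.09987$ | $0.19409$ | $0.35644$ |
| $0.296s+\phi(s)$ | $0$ | $0.02960$ | $0.10000$ | $0.19420$ | $0.35656$ |

Substituting into (13) and using $\lambda\le0.296$ proves the lemma. ∎
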